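\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\cX}{{\mathcal{X}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\KO}{{\widetilde{KO}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\title{Curvature and stable homotopy: immersing spheres into the unit ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

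\begin{abstract}
We determine which homotopy spheres, and which regular homotopy classes of the standard sphere, occur as hypersurfaces in the unit ball with principal curvatures bounded independently of the dimension. A homotopy $n$-sphere that bounds a parallelizable manifold has such an immersion. Any other one needs curvature at least $c\sqrt n$, whether or not it admits positive scalar curvature; this answers a question of Gromov. A regular homotopy class of $S^n$ contains such an immersion if its Smale invariant lies in the kernel of the $J$-homomorphism, and needs curvature at least $(n+1)/\pi-1$ otherwise. The lower bounds come from Gaussian smoothing and from the equivariant $K$-theory of polynomial loops in a tubular neighbourhood.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

In his 2017 list of problems on scalar curvature \cite[Sect.~6]{GromovDozen}, Gromov asks how strongly a closed manifold has to bend in order to fit into the unit ball. For an immersion $\imath$ of a closed $n$-manifold $M$ into the closed unit ball of $\R^{n+1}$, write $\kappa(\imath)$ for the largest absolute value of its principal curvatures, and write $\kappa(M)$ for the infimum over all $\imath$. If $M$ has no metric of positive scalar curvature, the Gauss equation leads to
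\begin{equation}
\kappa(M)\geq c\sqrt n .
\label{eq:gauss}
\end{equation}
This applies to the exotic spheres found by Hitchin \cite{Hitchin}. Gromov points out that all estimates known to him depend on the absence of positive scalar curvature. He asks how sharp \eqref{eq:gauss} is, and whether similar inequalities hold for the exotic spheres that do admit positive scalar curvature.

For Hitchin spheres the estimate has since been improved. The band width inequality of \cite{GromovMetric}, in the spin version of Cecchini \cite{Cecchini} and Zeidler \cite{Zeidler}, gives a bound which is asymptotic to $n/\pi$; see \cite{GromovDesigns,GromovLectures}. This is again an argument about scalar curvature. There are also sharp results below small absolute thresholds for the curvature, due to Petrunin \cite{Petrunin}, Chodosh and Li \cite{ChodoshLi}, and Duan and Tian \cite{DuanTian}, but these do not grow with the dimension.

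A refinement of the problem, posed in \cite[Sect.~1.1]{GromovDesigns}, is to find the infimum $\kappa(\xi)$ of the curvature over a given regular homotopy class $\xi$. Gromov obtains upper bounds of order $n^{3/2}$ there. Scalar curvature obstructions on $M$ cannot give a lower bound in the classical case $M=S^n$, where the classes were determined by Smale \cite{Smale}.

In this article we will decide, for both problems, when the curvature stays bounded as the dimension grows. We find absolute constants $c,C>0$ such that every homotopy sphere $\Sigma$ of dimension $n\geq5$ satisfies
\begin{equation}
\begin{aligned}
\kappa(\Sigma)&\leq C &&\text{if $\Sigma$ bounds a parallelizable manifold,}\\
\kappa(\Sigma)&\geq c\sqrt n &&\text{otherwise.}
\end{aligned}
\label{eq:intro_exotic}
\end{equation}
So the answer to Gromov's second question is yes, with precisely the spheres in $bP_{n+1}$ as exceptions. For a regular homotopy class $\xi$ of immersions $S^n\to\R^{n+1}$ with stable Smale invariant $\Omega(\xi)\in\pi_n(SO)$ we find
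\begin{equation}
\begin{aligned}
\kappa(\xi)&\leq C &&\text{if } J\Omega(\xi)=0,\\
\kappa(\xi)&\geq \frac{n+1}{\pi}-1 &&\text{otherwise.}
\end{aligned}
\label{eq:intro_smale}
\end{equation}
For Hitchin spheres we obtain $\kappa(\Sigma)\geq 2(n+1)/\pi-1$, which is asymptotically twice the bound from scalar curvature. In the unbounded cases we do not determine the exact rate of growth.

The lower bounds are statements about the framed cobordism class $[\imath]\in\pi_n^s$ of an arbitrary cooriented hypersurface. We begin by describing this class in terms of a flat tubular neighbourhood. We then average the normal coordinate against wider and wider Gaussians, and show that its zero set traces out a null-cobordism if $\kappa(\imath)<c\sqrt n$. The tools are the usual Poincar\'e and Bochner inequalities of Gaussian space \cite{BGL}; compare \cite{CCW} for a recent use of such a variance estimate for maps of non-zero degree. Our difficulty is that an immersed tube has an uncontrolled number of sheets, and the average has to be taken over one sheet at a time.

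For the linear bound we consider those loops in the tube whose image is a trigonometric polynomial. They refine $[\imath]$ to a sequence of $O(2)$-equivariant stable homotopy classes, and a comparison of Euler classes in $K$-theory shows that the Adams invariants of $[\imath]$ vanish. The use of polynomial loops is modelled on Givental's work on projective hypersurfaces \cite{Givental}. The passage from a compact solution set to a divisibility of Euler classes follows Furuta \cite{Furuta} and Bauer--Furuta \cite{BauerFuruta}. Finally, we obtain the upper bounds by carrying out Milnor's plumbing construction with control on the curvature.

\section{The geometry of hypersurfaces in the unit ball}
\label{sec:geometry}

All manifolds and immersions are smooth, and a constant is called \emph{absolute} if it does not depend on any of the data, in particular not on the dimension.

\subsection{Bands}

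Both lower bounds will only use the following structure.

\begin{definition}
A \emph{band} of codimension $k\geq1$ and radius $R$ consists of a manifold $X$ without boundary of dimension $N=n+k$, where $n\geq 1$, together with
\begin{enumerate}
\item a local diffeomorphism $\varpi:X\to\R^N$ with $|\varpi|\leq R$, which we use to give $X$ a flat metric;
\item a smooth proper map $F$ from $X$ to the open unit ball of $\R^k$, with operator norm $\|dF\|\leq1$.
\end{enumerate}
\end{definition}

The map $\varpi$ parallelizes $X$, so a regular fibre of $F$ is a closed stably framed $n$-manifold. We call its class $x\in\pi_n^s$ the \emph{class of the band}. Similarly, an immersion $\imath:M^n\to\R^{n+1}$ with unit normal $\nu$ trivializes $TM\oplus\R\nu$ and so defines a class $[\imath]\in\pi_n^s$. The signs of these classes will play no role.

\begin{lemma}
\label{lem:tube}
Let $\imath$ be a cooriented immersion of a closed $n$-manifold $M$ into the unit ball of $\R^{n+1}$. Then $[\imath]$ is the class of a band of codimension one and radius $\kappa(\imath)+1$.
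\end{lemma}
\begin{proof}
Take $X=M\times(-1,1)$, $\varpi(y,s)=\kappa(\imath)\imath(y)+s\nu(y)$ and $F(y,s)=s$. The principal curvatures of $\kappa(\imath)\imath$ lie in $[-1,1]$, so $\varpi$ is a local diffeomorphism. The vector $\partial_s$ has unit length and is orthogonal to the level sets of $F$, so $\|dF\|=1$.
\end{proof}

\subsection{The collapse class}
\label{sec:collapse}

We recall the equivariant form of the Pontryagin--Thom construction. Let $G$ be a compact Lie group. For orthogonal representations $A$ and $B$ we write $\{S^A,S^B\}^G$ for the group of stable $G$-maps between their one-point compactifications, and we write $a$ for any map induced by an inclusion of representations.

Suppose that $\varpi:Y\to A$ is an equivariant local diffeomorphism and that $\Phi:Y\to B$ is a continuous equivariant map with compact zero set. Choose a relatively compact invariant open neighbourhood $Y_0$ of this set. By the Mostow--Palais theorem there is a smooth equivariant map $\jmath$ from $Y$ to a representation $U$ which is injective on $\overline{Y_0}$. For small $\delta>0$ we have $|\Phi|>\delta$ on $\partial Y_0$, and
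\begin{equation*}
(y,u)\mapsto(\varpi(y),\jmath(y)+u)
\end{equation*}
identifies $Y_0\times\{|u|<2\delta\}$ with an open subset of $A\oplus U$. Sending $(y,u)$ to $(\Phi(y),u)$, and all other points to the base point, we obtain a map
\begin{equation*}
S^{A\oplus U}\to (B\oplus U)/\{|\cdot|\geq\delta\}\cong S^{B\oplus U}.
\end{equation*}
Its class $[Y,\Phi]\in\{S^A,S^B\}^G$ is independent of the choices and has the following standard properties.
\begin{enumerate}
\item[(C1)] It is invariant under homotopies of $\Phi$ whose total zero set is compact.
\item[(C2)] Restricting $\Phi$ to $\varpi^{-1}(A')$, for a subrepresentation $A'\subset A$, gives $[Y,\Phi]\circ a$.
\item[(C3)] Viewing $\Phi$ as a map into a larger representation gives $a\circ[Y,\Phi]$.
\end{enumerate}
For a band and the trivial group, $[X,F]$ is the class of the band.

\section{Gaussian smoothing of a band}
\label{sec:gauss}

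Throughout this section $X$ is a band of codimension one and radius $R$. Our goal is to construct a null-cobordism when $R$ is small compared to $\sqrt N$. We fix a sufficiently small absolute constant $\lambda>0$ and put
\begin{equation*}
\varepsilon=\lambda^2,\qquad \tau=\lambda^3 .
\end{equation*}
The constants implied by $O(\cdot)$ are absolute and do not depend on $\lambda$. We abbreviate $\langle s\rangle=\min(1,\max(0,s))$.

\subsection{Sheets}

For $z=(y,t)\in\R^N\times(0,\tau)$ let $\gamma_z$ be the Gaussian probability measure on $\R^N$ with mean $y$ and covariance $t\cdot\mathrm{id}$. Pulling back its density gives a measure $\mu_z$ on $X$. Thus
\begin{equation*}
\mu_z(A)=\int m_A\,d\gamma_z,\qquad\text{where } m_A(b)=\#\bigl(A\cap\varpi^{-1}(b)\bigr).
\end{equation*}
We set $E_z(w)=t\int|\nabla w|^2\,d\mu_z$, and we omit $z$ when it is fixed. A \emph{cut-off} is a compactly supported Lipschitz function $X\to[0,1]$. The following form of the Poincar\'e inequality is insensitive to the size of the fibres of $\varpi$.

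\begin{lemma}
\label{lem:poincare}
Every cut-off $w$ satisfies
\begin{align}
\gamma\{m_{\{w>0\}}=0\}\cdot\mu\{w=1\}&\leq E(w),\label{eq:P0}\\
\gamma\{m_{\{w>0\}}\leq1\}\cdot\bigl(\mu\{w=1\}-1\bigr)&\leq E(w).\label{eq:P1}
\end{align}
\end{lemma}
\begin{proof}
For $j=0,1$ and $b\in\R^N$, let $Q_j(b)$ be the Euclidean distance from the vector of values of $w$ on $\varpi^{-1}(b)$ to the set of vectors with at most $j$ non-zero entries. Over a small neighbourhood of $b$, the support of $w$ is contained in finitely many disjoint local sections of $\varpi$. Hence $Q_j$ is Lipschitz with compact support, and $|\nabla Q_j|^2$ is almost everywhere bounded by the sum of $|\nabla w|^2$ over the fibre. The Gaussian Poincar\'e inequality gives $\Var_\gamma(Q_j)\leq t\int|\nabla Q_j|^2d\gamma\leq E(w)$. By Cauchy--Schwarz we also have $\Var_\gamma(Q_j)\geq\gamma\{Q_j=0\}\int Q_j^2\,d\gamma$. It remains to note that $Q_j=0$ exactly where $m_{\{w>0\}}\leq j$, and that $Q_j^2\geq m_{\{w=1\}}-j$.
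\end{proof}

\begin{definition}
A \emph{$\delta$-sheet} at $z$ is a cut-off $u$ such that
\begin{equation*}
E_z(u)<\delta,\qquad 1-\delta<\mu_z\{u=1\}\leq\mu_z\{u>0\}<1+\delta .
\end{equation*}
An $\varepsilon$-sheet is simply called a \emph{sheet}. Its \emph{height} $h_z(u)$ is the $\mu_z$-average of $F$ over $\{u>0\}$. Two sheets $u,v$ are \emph{equivalent} if $\mu_z\{u>0,\,v>0\}>\frac12$.
\end{definition}

For a sheet, \eqref{eq:P0} and the inequality $\int m_{\{u>0\}}d\gamma<1+\varepsilon$ give
\begin{equation}
\gamma\{m_{\{u>0\}}=0\}\leq2\varepsilon,\qquad \gamma\{m_{\{u>0\}}\geq2\}\leq3\varepsilon .
\label{eq:single}
\end{equation}
So a sheet selects a single point in most fibres.

\begin{lemma}
\label{lem:sheets}
Let $u$ and $v$ be sheets at $z$.
\begin{enumerate}
\item The number $\mu\{u>0,\,v>0\}$ is either $O(\varepsilon)$ or $1+O(\varepsilon)$. Consequently, equivalence is an equivalence relation, and the heights of equivalent sheets differ by $O(\varepsilon)$.
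\item We have $|F-h(u)|<\frac1{20}$ on $\{u>0\}$, except on a set of $\mu$-measure $O(\varepsilon)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $w=\min(u,v)$ and $\beta=\mu\{w>0\}<1+\varepsilon$. Then $E(w)<2\varepsilon$ and $\mu\{w=1\}\geq\beta-4\varepsilon$. If $4\varepsilon<\beta<1$, inequality \eqref{eq:P0} gives $(1-\beta)(\beta-4\varepsilon)<2\varepsilon$. This proves the alternative. For equivalent sheets the sets $\{u>0\}$ and $\{v>0\}$ therefore differ in measure $O(\varepsilon)$, and the rest of (1) follows.

For (2), let $s$ be a median of $F$ on $\{u>0\}$ and put $w=\min(u,\langle\pm100(F-s)\rangle)$. Then $E(w)=O(\varepsilon)$ because $t<\varepsilon$, and $\mu\{w>0\}\leq\frac23$. By \eqref{eq:P0} we get $\mu\{w=1\}=O(\varepsilon)$. Hence $|F-s|<\frac1{100}$ on $\{u>0\}$ outside a set of measure $O(\varepsilon)$, and so $|h(u)-s|\leq\frac1{100}+O(\varepsilon)$.
\end{proof}

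\subsection{Improvement of a sheet}

A sheet remains a sheet when $z$ moves slightly. In order to continue it over a long distance, we need to show that the defining inequalities improve themselves.

\begin{proposition}
\label{prop:improve}
Every sheet $u$ with $|h(u)|\leq\frac14$ is equivalent to an $\frac\varepsilon2$-sheet supported in $\{|F|\leq\frac35\}$.
\end{proposition}
\begin{proof}
Let $X'=\{|F|<\frac9{10}\}$, and let $v\in H^1(X')$ minimize $\int_{X'}\bigl(t|\nabla v|^2+\lambda(v-u)^2\bigr)d\mu$. Comparing with $u$ we find
\begin{equation}
t\int_{X'}|\nabla v|^2d\mu\leq\varepsilon,\qquad\int_{X'}(v-u)^2d\mu\leq\lambda .
\label{eq:minimizer}
\end{equation}
The Euler--Lagrange equation is $\cL v=\lambda(v-u)$, where $\cL=t\Delta-(\varpi-y)\cdot\nabla$. Since $u$ is Lipschitz, $v$ is locally of class $C^2\cap H^3$. Differentiating in the flat coordinates gives
\begin{equation*}
\cL v_i=v_i+\lambda(v_i-u_i),\qquad v_i=\partial_iv,\quad u_i=\partial_iu .
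\end{equation*}
Let $\theta=\langle8-10|F|\rangle$. Integration by parts shows that $\int\theta^2v_i\cL v_i\,d\mu\leq t\int|\nabla\theta|^2v_i^2\,d\mu$, and we have $v_i(v_i-u_i)\geq-\frac14u_i^2$. Summing over $i$ and using \eqref{eq:minimizer} we obtain
\begin{equation}
t\int\theta^2|\nabla v|^2d\mu\leq\Bigl(\frac\lambda4+100t\Bigr)\varepsilon=O(\lambda^3).
\label{eq:bochner}
\end{equation}

Now put $g=\langle6-10|F|\rangle v$. This is a Lipschitz function supported in $\{|F|\leq\frac35\}$, where $\theta=1$. From \eqref{eq:minimizer}, \eqref{eq:bochner} and $t<\lambda^3$ we get
\begin{equation*}
E(g)=O(\lambda^3).
\end{equation*}
By Lemma \ref{lem:sheets}(2) the set $\{u>0,\,|F|>\frac12\}$ has measure $O(\varepsilon)$. Together with \eqref{eq:minimizer} this yields $\int(g-u)^2d\mu=O(\lambda)$, so that $\mu\{|g-u|\geq\frac16\}=O(\lambda)$. In view of \eqref{eq:single} it follows that
\begin{equation*}
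\mu\{g\geq\tfrac56,\,u=1\}>\tfrac12,\qquad\gamma\{m_{\{g>1/6\}}\leq1\}>\tfrac12 .
\end{equation*}
We apply \eqref{eq:P0} to $\langle6g-4\rangle$ and \eqref{eq:P1} to $\langle6g-1\rangle$. This gives
\begin{equation*}
\mu\{g\geq\tfrac23\}\geq1-O(\lambda^3),\qquad\mu\{g\geq\tfrac13\}\leq1+O(\lambda^3).
\end{equation*}
Hence $\langle3g-1\rangle$ is an $O(\lambda^3)$-sheet, and it is equivalent to $u$. As $\varepsilon=\lambda^2$, this proves the claim.
\end{proof}

\subsection{The null-cobordism}

Let $\cX$ be the set of pairs $(z,[u])$, where $[u]$ is an equivalence class of sheets at $z$. Each cut-off $u$ defines a section $z\mapsto(z,[u])$ over the open set of those $z$ at which it is a sheet. Two such sections agree on an open and closed subset of their common domain, because $\mu_z\{u>0,\,v>0\}$ is continuous in $z$ and never equals $\frac12$. These sections therefore make $\cX$ into a Hausdorff manifold, with a local diffeomorphism
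\begin{equation*}
\cX\to\R^N\times(0,\tau).
\end{equation*}
In particular $\cX$ is parallelized. It carries a Riemannian metric and so is paracompact. Patching the smooth functions $z\mapsto h_z(u)$ with a partition of unity, we obtain a smooth function $\cF$ on $\cX$ such that
\begin{equation*}
|\cF(z,[u])-h_z(u)|\leq\tfrac1{20}
\end{equation*}
for every sheet $u$ at $z$. We write $\cX_t$ for the part of $\cX$ over $\R^N\times\{t\}$.

\begin{lemma}
\label{lem:proper}
For $0<t_0<t_1<\tau$, the subset of $\cX$ on which $|\cF|\leq\frac15$ and $t_0\leq t\leq t_1$ is compact. Moreover, $\cX_t$ is empty if $Nt>4R^2$.
\end{lemma}
\begin{proof}
If there is a sheet at $z=(y,t)$, then by \eqref{eq:single} the ball of radius $R$ about the origin has $\gamma_z$-measure at least $1-2\varepsilon$. This forces $|y|\leq R$. The squared distance of two independent samples from $\gamma_z$ is $2t$ times a chi-squared variable with $N$ degrees of freedom. By the Paley--Zygmund inequality it is at least $Nt$ with probability at least $\frac1{12}$. So we must also have $Nt\leq4R^2$.

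Now let $(z_i,[u_i])$ be a sequence in the given subset. We may assume that $z_i\to z$ and, by Proposition \ref{prop:improve}, that $u_i$ is an $\frac\varepsilon2$-sheet at $z_i$ supported in the compact set $\{|F|\leq\frac35\}$. The ratio $d\mu_{z'}/d\mu_z$ tends to $1$ uniformly as $z'\to z$. Hence there is a ball around $z$ on which all $u_i$ with large $i$ are sheets. By Rellich's theorem a subsequence of the $u_i$ converges in $L^2(\mu_z)$. Inequivalent sheets have $L^2$-distance at least $\frac12$, so the members of this subsequence are eventually equivalent at $z$. They then define the same section over the ball, and the corresponding points $(z_i,[u_i])$ converge.
\end{proof}

The next step is to recover the band from $\cX_t$ for small $t$.

\begin{lemma}
\label{lem:initial}
For all sufficiently small $t_0>0$ there is an open embedding $\sigma:\{|F|<\frac12\}\to\cX_{t_0}$ over $\R^N$ such that $|\cF\circ\sigma-F|\leq\frac1{10}$. Its image contains all points of $\cX_{t_0}$ with $|\cF|\leq\frac15$.
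\end{lemma}
\begin{proof}
Let $b\in X$ with $|F(b)|<\frac12$. Since $F$ is proper and $1$-Lipschitz, every segment of length less than $\frac12$ starting at $\varpi(b)$ lifts to a path starting at $b$. So $\varpi$ maps the open ball of radius $\frac12$ about $b$ diffeomorphically onto a Euclidean ball. By uniqueness of lifts, these balls are disjoint for distinct points of a fibre. Put $u_b=\langle2-100\dist(b,\cdot)\rangle$.

Let $\ell\geq1$ bound the cardinality of the fibres of $\varpi$ on the compact set $\{|F|\leq\frac12\}$. If $t_0$ is small, then for all $b$ as above and $z=(y,t_0)$ with $y=\varpi(b)$ we have
\begin{equation}
\ell\,E_z(u_b)<\varepsilon,\qquad\ell\,\gamma_z\{|\cdot-y|\geq\tfrac1{100}\}<\varepsilon .
\label{eq:t0}
\end{equation}
Thus $u_b$ is a sheet at $z$, and we define $\sigma(b)=(z,[u_b])$. This map is injective. Near a point $b_0$ it agrees with the section defined by $u_{b_0}$, so it is an open embedding. The estimate for $\cF\circ\sigma$ follows from $|h_z(u_b)-F(b)|\leq\frac1{50}$.

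Suppose that $u$ is a sheet at $(y,t_0)$ with $|h(u)|\leq\frac14$ whose class is not in the image. Let $b_j$ be the points of $\varpi^{-1}(y)$ with $|F|<\frac12$, and put $w_j=\min(u,u_{b_j})$. Then $\mu\{w_j>0\}\leq\frac12$, and the $w_j$ have disjoint supports. So \eqref{eq:P0} and \eqref{eq:t0} give
\begin{equation*}
\sum_j\mu\{w_j=1\}\leq2\sum_jE(w_j)\leq4\varepsilon .
\end{equation*}
On the other hand, every point with $u=1$, $|F|<\frac3{10}$ and $|\varpi-y|<\frac1{100}$ lies in one of the sets $\{w_j=1\}$. By Lemma \ref{lem:sheets}(2) and \eqref{eq:t0} these points have measure at least $1-O(\varepsilon)$, which is a contradiction.
\end{proof}

\begin{proposition}
\label{prop:null}
The class of a band of codimension one with $8R^2<\tau N$ is zero.
\end{proposition}
\begin{proof}
Take $t_1=\tau/2$, so that $\cX_{t_1}$ is empty, and take $t_0<t_1$ as in Lemma \ref{lem:initial}. Let $s\in(-\frac15,\frac15)$ be a regular value of $\cF$ and of its restriction to $\cX_{t_0}$. By Lemma \ref{lem:proper}, the part of $\cF^{-1}(s)$ with $t_0\leq t\leq t_1$ is a compact stably framed manifold. Its boundary is identified by $\sigma$ with the zero set of $\cF\circ\sigma-s$. On $\{|F|<\frac12\}$, the zeros of the linear homotopy from this function to $F$ stay in $\{|F|\leq\frac3{10}\}$. By (C1) the boundary therefore represents the class of the band.
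\end{proof}

\section{Polynomial loops in a band}
\label{sec:loops}

We now let $X$ be a band of arbitrary codimension $k$, with radius $R$ and class $x\in\pi_n^s$, and we put $\Lambda=\pi R/2$. We will show that the Adams invariants of $x$, which are recalled in Appendix \ref{sec:app}, vanish in a much larger range than that of Proposition \ref{prop:null}.

\subsection{The loop classes}

Let $G=O(2)$ act on the circle $\R/2\pi\Z$ by rotations and reflections. For $j\geq1$ let $L_j$ be the representation spanned by the functions $\cos js$ and $\sin js$, and set
\begin{equation*}
V_D=(L_1\oplus\dots\oplus L_D)\otimes\R^N,\qquad W_K=(L_1\oplus\dots\oplus L_K)\otimes\R^k .
\end{equation*}
Let $X_D$ be the space of continuous loops $\alpha$ in $X$ for which $\varpi\circ\alpha$ is a trigonometric polynomial of degree at most $D$, with the uniform topology. A polynomial $P$ close to $\varpi\circ\alpha$ has a unique lift close to $\alpha$, namely $s\mapsto\exp_{\alpha(s)}(P(s)-\varpi(\alpha(s)))$. So $X_D$ is a $G$-manifold with an equivariant local diffeomorphism to $\R^N\oplus V_D$. Note that $X_0=X$ consists of the constant loops. We define
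\begin{equation*}
\Phi_{D,K}:X_D\to\R^k\oplus W_K
\end{equation*}
by sending $\alpha$ to the partial sum of order $K$ of the Fourier series of $F\circ\alpha$. We call the pair $(D,K)$ \emph{admissible} if $K+1>\Lambda D$.

\begin{lemma}
\label{lem:compact}
If $(D,K)$ is admissible, then the zero set of $\Phi_{D,K}$ is compact.
\end{lemma}
\begin{proof}
We use two classical inequalities \cite{Bohr,DeVoreLorentz}. Bernstein's inequality states that $\|P'\|_\infty\leq D\|P\|_\infty$ for a trigonometric polynomial of degree at most $D$. The Bohr--Favard inequality states that
\begin{equation*}
\|g\|_\infty\leq\frac{\pi}{2(K+1)}\|g'\|_\infty
\end{equation*}
if all Fourier coefficients of $g$ of order at most $K$ vanish. Both extend to vector-valued functions by taking inner products with unit vectors.

By the first inequality every loop in $X_D$ has speed at most $RD$. By the second, a zero of $\Phi_{D,K}$ takes values in the set where $|F|\leq\Lambda D/(K+1)<1$. This set is compact, so the Arzel\`a--Ascoli theorem applies.
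\end{proof}

For admissible pairs, Section \ref{sec:collapse} thus provides classes
\begin{equation*}
\phi_{D,K}=[X_D,\Phi_{D,K}]\in\{S^{n+V_D},S^{W_K}\}^G .
\end{equation*}
The class $\phi_{0,0}$ is $x$ with the trivial action. If $(D,K)$ is admissible, $D'\leq D$ and $K'\geq K$, then
\begin{equation}
\phi_{D,K}\circ a=\phi_{D',K},\qquad\phi_{D,K'}=a\circ\phi_{D,K}.
\label{eq:compatible}
\end{equation}
The first identity is (C2). The second follows from (C1) and (C3) by scaling the Fourier coefficients of order greater than $K$ to zero. In particular we have the factorization
\begin{equation}
\phi_{D,K}\circ a=a\circ x\quad\text{in }\{S^n,S^{W_K}\}^G .
\label{eq:factor}
\end{equation}

To treat the $e$-invariant we also need to know that the loop classes are torsion.

\begin{lemma}
\label{lem:torsion}
If $2k\Lambda<n+1$, then every $\phi_{D,K}$ has finite order.
\end{lemma}
\begin{proof}
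We use induction on $D$. For $D=0$ the claim holds because $\pi_n^s$ is finite. For $D\geq1$ it suffices by \eqref{eq:compatible} to consider $K=\lfloor\Lambda D\rfloor$, and the restriction $\phi_{D-1,K}$ has finite order. We pass from $V_{D-1}$ to $V_D$ by adding one copy of $L_D$ at a time. It is then enough to show that
\begin{equation}
a^*:\{S^{n+V'+L_D},S^{W_K}\}^G\to\{S^{n+V'},S^{W_K}\}^G
\label{eq:restriction}
\end{equation}
has torsion kernel whenever $V'\supset V_{D-1}$.

The unit circle of $L_D$ is $G/H$, where $H$ is dihedral of order $2D$. The cofibre sequence $G/H_+\to S^0\to S^{L_D}$ shows that the kernel of \eqref{eq:restriction} is a quotient of $\{S^{n+1+V'},S^{W_K}\}^H$. For a finite group $H$ one has $\{S^A,S^B\}^H\otimes\Q=0$ provided that $\dim A^\Gamma\neq\dim B^\Gamma$ for all subgroups $\Gamma\subset H$ \cite[App.~A]{GreenleesMay}.

Suppose that $\Gamma\subset H$ contains exactly $m$ rotations, and write $D=jm$. Put $\delta=1$ if $\Gamma$ contains a reflection and $\delta=2$ otherwise. Then $L_i^\Gamma$ has dimension $\delta$ if $m$ divides $i$, and is zero otherwise. Since $k\Lambda<N$, we find
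\begin{align*}
n+1+\dim(V')^\Gamma-\dim W_K^\Gamma&\geq n+1+\delta N(j-1)-\delta k\Lambda j\\
&\geq(n+1-2k\Lambda)+\delta(N-k\Lambda)(j-1)>0.\qedhere
\end{align*}
\end{proof}

\subsection{Comparison of Euler classes}

The irreducible real representations of $G$ are $1$, $\det$ and the $L_j$. All of them have endomorphism ring $\R$. Hence $\KO_G(Y)=RO(G)\otimes\KO(Y)$ for a finite complex $Y$ with trivial action \cite{Segal}. Restricting characters to the rotations, parametrized by $q\in S^1$, gives a surjective ring homomorphism
\begin{equation*}
\chi:RO(G)\to\Z[q+q^{-1}]\qquad\text{with kernel }\Z\cdot(1-\det).
\end{equation*}

Let $U$ be a spin representation of $G$ whose dimension is divisible by $8$. Multiplication by its Bott class $\beta_U$ is an isomorphism $\KO_G(Y)\to\KO_G(Y\wedge S^U)$ \cite[Thm.~6.1]{Atiyah}. The Euler class $e_U=a^*\beta_U\in RO(G)$ is the difference of the two half-spin representations.

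Each block $L_{8i+1}\oplus\dots\oplus L_{8i+8}$ is such a representation. Indeed, its restriction to the diagonal subgroup $O(1)\times O(1)$ is four times that of $L_1\oplus L_2$. This subgroup detects $H^*(BG;\FF_2)$, so the first two Stiefel--Whitney classes of the block vanish. We fix a spin structure on each block. If $D$ and $K$ are multiples of $8$, we give $V=V_D$ and $W=W_K$ the product spin structures, and then
\begin{equation*}
P_V:=\chi(e_V)=\pm\prod_{j=1}^D(q^{j/2}-q^{-j/2})^N,\qquad P_W:=\chi(e_W)=\pm\prod_{j=1}^K(q^{j/2}-q^{-j/2})^k .
\end{equation*}
For a prime $p$ we write $\ord_p$ for the order of vanishing at $q=1$ of a Laurent polynomial reduced modulo $p$. The next lemma is the reason for considering loops of high degree.

\begin{lemma}
\label{lem:orders}
Suppose that $k\Lambda<N$ and let $p$ be a prime. There are positive multiples $D$ and $K$ of $8$ such that $(D,K-8)$ is admissible and $\ord_pP_W<\ord_pP_V$.
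\end{lemma}
\begin{proof}
The number $\ord_p(q^j-1)$ is the largest power of $p$ dividing $j$. Therefore
\begin{equation*}
\sum_{j=1}^D\ord_p(q^j-1)=D+\sum_{i\geq1}(p^i-p^{i-1})\Bigl\lfloor\frac D{p^i}\Bigr\rfloor=\Bigl(1-\frac1p\Bigr)D\log_pD+O(D).
\end{equation*}
Choose $K=\Lambda D+O(1)$ such that $(D,K-8)$ is admissible. As $D\to\infty$, the ratio $\ord_pP_W/\ord_pP_V$ then tends to $k\Lambda/N<1$.
\end{proof}

\subsection{Relation to the Adams invariants}

We can now apply $K$-theory to the factorization \eqref{eq:factor}.

\begin{proposition}
\label{prop:adams}
Let $x\in\pi_n^s$ be the class of a band of codimension $k$ and radius $R$.
\begin{enumerate}
\item If $\pi kR<2(n+k)$, then $d(x)=0$.
\item If $\pi kR<2(n+k)$ and $n\equiv0,1\bmod8$, then $e_2(x)=0$.
\item If $\pi kR<n+1$ and $n\equiv3\bmod4$, then $e(x)=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
In each case $k\Lambda<N$. We choose $D$ and $K$ as in Lemma \ref{lem:orders}, with $p=2$ in the first two cases and an arbitrary prime $p$ in the third. Write $\phi=\phi_{D,K}$.

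(1) We may assume that $n\equiv1,2\bmod8$. We have $\phi^*\beta_W=h\beta_V$ for some $h\in RO(G)\otimes\KO(S^n)$, and \eqref{eq:factor} gives
\begin{equation}
P_V\,\chi(h)=P_W\,d(x).
\label{eq:primary}
\end{equation}
Since $P_V$ does not divide $P_W$ modulo $2$, it follows that $d(x)=0$.

(2) We first check that $\phi^*\beta_W=0$. Define $h'$ in the same way as $h$, but for $\phi_{D,K-8}$. The analogue of \eqref{eq:primary} and $d(x)=0$ give $\chi(h')=0$, so $h'$ is a multiple of $1-\det$. By \eqref{eq:compatible} we have $h=e_{W'}h'$, where $W'$ is the complement of $W_{K-8}$ in $W_K$. Every reflection fixes a non-zero vector in $W'$, so the character of $e_{W'}$ vanishes on reflections. Hence $e_{W'}(1-\det)=0$ and $h=0$.

We represent $x$ by a map $S^{8b+n}\to S^{8b}$ with mapping cone $C_x$, and use the generators $\zeta,\omega$ of $\KO(C_x)$ from the appendix. Choose $b$ and a spin representation $U$ of dimension divisible by $8$ so large that, after suspension by $\R^{8b}\oplus U$, the class $\phi$ is represented by a $G$-map and \eqref{eq:factor} by a $G$-homotopy. We obtain a map of mapping cones
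\begin{equation*}
g:C_x\wedge S^U\to C_\phi ,
\end{equation*}
which is induced by $0\subset W$ on the bottom sphere and by $0\subset V$ on the top sphere. Since $\phi^*\beta_W=0$, the Bott class of the bottom sphere of $C_\phi$ extends to a class $Z\in\KO_G(C_\phi)$. Then
\begin{equation*}
g^*Z=(e_W\zeta+y\omega)\beta_U\qquad\text{for some }y\in RO(G).
\end{equation*}
Define $\rho_U,\rho_W\in RO(G)$ by $\psi^3\beta_U=\rho_U\beta_U$ and $\psi^3\beta_W=\rho_W\beta_W$. Their virtual dimensions are powers of $3$, and $\psi^3e_W=\rho_We_W$. The class $\psi^3Z-3^{4b}\rho_U\rho_WZ$ vanishes on the bottom sphere, so it comes from the top sphere. Its pull-back by $g$ therefore lies in $e_VRO(G)\,\omega\beta_U$. A direct computation shows that this pull-back equals
\begin{equation}
\rho_U\bigl(e_2(x)\rho_We_W+\psi^3y+\rho_Wy\bigr)\,\omega\beta_U .
\label{eq:secondary}
\end{equation}

We apply $\chi$, reduce modulo $2$, and work in the field $\FF_2((s))$ with $s=q+q^{-1}=q^{-1}(q-1)^2$. Here $\psi^3$ acts by $s\mapsto s+s^3$. The images of $\rho_U$ and $\rho_W$ are units of $\FF_2[[s]]$, and $P_V/P_W\in s\FF_2[[s]]$ by the choice of $D$ and $K$. Dividing the coefficient in \eqref{eq:secondary} by the image of $\rho_U\rho_We_W$, we find that
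\begin{equation*}
e_2(x)+\psi^3f+f\in s\FF_2[[s]],\qquad\text{where }f=\chi(y)/P_W .
\end{equation*}
However, $\psi^3$ preserves the constant term of a Laurent series over $\FF_2$. This is clear for power series. For $i>0$ the constant term of $s^{-i}(1+s^2)^{-i}$ is zero if $i$ is odd. If $i=2j$ it is $\binom{3j-1}{j}=2\binom{3j-1}{j-1}$, which is again zero. We conclude that $e_2(x)=0$.

(3) By Lemma \ref{lem:torsion} there is an integer $m\geq1$ which annihilates both $x$ and $\phi$. Let $Y=S^n\cup_mD^{n+1}$ and choose stable extensions $\bar x:Y\to S^0$ and $\bar\phi:Y\wedge S^V\to S^W$, the first non-equivariant and the second equivariant. As recalled in the appendix, $\KO(Y)=\Z/m$ and $e(x)=\pm r/m$, where $r=\bar x^*1$. By \eqref{eq:factor}, the difference $\bar\phi\circ a-a\circ\bar x$ factors through a stable $G$-map $\delta:S^{n+1}\to S^W$.

We claim that $\chi(\delta^*\beta_W)=0$. Complexification is injective on $\KO(S^{n+1})$, so it suffices to show that $\delta$ induces zero in complex $SO(2)$-equivariant $K$-theory. Represent $\delta$ by an $SO(2)$-map
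\begin{equation*}
S^{n+1+U_0+U_1}\to S^{W+U_0+U_1},
\end{equation*}
where $U_0$ is trivial of even dimension and $U_1$ has no non-zero fixed vectors. On the source, restriction to the fixed sphere is injective in $K$-theory, since it is multiplication by a non-zero Euler class in the domain $\Z[q^{\pm1}]$. The map of fixed spheres $S^{n+1+U_0}\to S^{U_0}$ induces zero, as one sees from the Chern character. This proves the claim.

It follows that $rP_W$ lies in the ideal $(m,P_V)$ of $\Z[q^{\pm1}]$. The extreme coefficients of $P_V$ are $\pm1$, so $\Z[q^{\pm1}]/(P_V)$ is a free abelian group. Since $\ord_pP_W<\ord_pP_V$, the class of $P_W$ in this group has a coordinate $l$ that is prime to $p$. Then $m$ divides $rl$, so the order of $e(x)$ is prime to $p$. As $p$ was arbitrary, $e(x)=0$.
\end{proof}

Before returning to hypersurfaces we record a consequence for maps between unit spheres.

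\begin{corollary}
Let $f:S^{n+k}\to S^k$ be a smooth map whose stable class has a non-zero Adams invariant. Then its Lipschitz constant $L$ is at least $\frac{n+1}{2\pi(k+1)}$.
\end{corollary}
\begin{proof}
The map $f$ is onto, so $L\geq1$. Choose $b\in S^k$ and put $F(y)=L^{-1}|y|f(y/|y|)-b$ on $\R^{n+k+1}\setminus\{0\}$. Then $\{|F|<1\}$ is a band of codimension $k+1$ and radius $2L$, whose class is the stable class of $f$. Now apply Proposition \ref{prop:adams}.
\end{proof}

\section{Immersions of spheres into the unit ball}
\label{sec:spheres}

It remains to construct immersions of bounded curvature in the cases where there is no obstruction. In higher codimension, $\kappa$ denotes the maximum length of $\mathrm{II}(v,v)$ over all unit tangent vectors $v$. We call an immersion \emph{controlled} if both $\kappa$ and the diameter of its image are bounded by absolute constants. A controlled immersion can be rescaled into the unit ball, with curvature still bounded by an absolute constant.

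\subsection{Plumbing with bounded curvature}

We will join immersions along flat discs. By a \emph{port} we mean a disc in the source which is mapped isometrically onto a flat round disc of radius $\frac18$.

\begin{lemma}
\label{lem:ports}
Consider an immersion of a closed manifold into Euclidean space with $\kappa\leq1$, and finitely many points at mutual intrinsic distances greater than $2$. There is a regular homotopy, moving points by at most $1$, to an immersion with disjoint ports around these points and with $\kappa\leq C_0$. Here $C_0$ is an absolute constant.
\end{lemma}
\begin{proof}
Project onto the tangent space at one of the points, and lift a radial segment. The largest angle $\vartheta$ between the tangent space along the lift and the initial one satisfies $\vartheta'\leq1/\cos\vartheta$. So $\sin\vartheta$ is at most the length of the segment. It follows that a neighbourhood of the point, of intrinsic radius less than $1$, is the graph of a function $g$ over the ball of radius $\frac12$. This function satisfies $|g|\leq1$, $\|dg\|\leq1$ and $\|d^2g\|\leq\cos^{-3}(\pi/6)<2$.

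Multiply $g$ by a fixed smooth function of the radius, with values in $[0,1]$, which is $0$ up to $\frac18$ and $1$ from $\frac14$ on. The second derivative of the product is bounded in operator norm by an absolute constant, and hence so is the curvature of its graph. Linear interpolation gives the regular homotopy.
\end{proof}

Recall that $bP_{n+1}$ denotes the group of homotopy $n$-spheres that bound parallelizable manifolds. For $n\geq5$ it is trivial if $n$ is even. If $n=2m-1$ it is a finite cyclic group, generated by the boundary of a plumbing $P$ of copies of the tangent disc bundle of $S^m$. The plumbing is along the tree $A_2$ if $m$ is odd. It is along $E_8$ if $m$ is even, and then $P$ has signature $\pm8$; see \cite{KervaireMilnor} and \cite[Ch.~V]{Browder}.

\begin{lemma}
\label{lem:plumbing}
There is an immersion $P\to\R^{2m}$ whose restriction to $\partial P$ is controlled.
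\end{lemma}
\begin{proof}
We start from the Whitney immersion
\begin{equation*}
\R^m\times\R\supset S^m\to\C^m,\qquad(y,h)\mapsto(1+ih)y .
\end{equation*}
It is Lagrangian, so its normal bundle is isomorphic to $TS^m$. It is also $O(m)$-equivariant, and $O(m)$ moves every great circle into $S^2\subset\R^2\times\R$. So the images of great circles have speed bounded below and acceleration bounded above by absolute constants. Hence the immersion is controlled. After rescaling, Lemma \ref{lem:ports} provides it with three ports.

Take one copy for each vertex of the tree. Place the copies one after another by rigid motions, in such a way that for each edge two ports meet orthogonally at their centres. Let $\delta=\min(\frac1{24},\frac1{2C_0})$. The normal disc bundles of radius $\delta$ are immersed, and their boundaries have $\kappa\leq1/\delta$. For each edge we identify the two copies of the product of $\delta$-discs around the centre, and we ignore all other intersections. This gives an immersion of the plumbing. For even $m$ the self-intersection numbers $\pm2$ of the spheres all have the same sign, since the rigid motions preserve the orientation of $\R^{2m}$.

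Near each centre the plumbing is given by $\min(|y_1|,|y_2|)\leq\delta$ in $\{|y_1|,|y_2|<3\delta\}\subset\R^m\times\R^m$. We round the corner along a fixed curve in the region $|y_1|,|y_2|\geq\delta$ of the $(|y_1|,|y_2|)$-plane. One principal curvature of the resulting hypersurface is the curvature of this curve. The others are at most $1/\delta$ in absolute value.
\end{proof}

The order of $bP_{n+1}$ is unbounded in $n$, so we need connected sums with an arbitrary number of summands. Since we work with immersions, the summands are allowed to overlap.

\begin{lemma}
\label{lem:sum}
Let $Q$ be a boundary connected sum of the ball $D^{n+1}$ with finitely many copies of $P$ or $-P$, possibly none. Then $\partial Q$ has a controlled immersion into $\R^{n+1}$ whose framing extends over $Q$. Its regular homotopy class contains controlled immersions with arbitrarily many disjoint ports.
\end{lemma}
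\begin{proof}
Consider a solid cylinder of radius $1$ and length $\ell$ around the first axis of $\R\times\R^n$, closed off by two fixed smooth convex caps of revolution. We immerse this ball by
\begin{equation*}
(s,y_1,y')\mapsto\bigl((2+y_1)e^{is},y'\bigr)\in\C\times\R^{n-1}.
\end{equation*}
On $\{|y|\leq1\}$ this map, its first two derivatives and the inverse of its differential are bounded by absolute constants. So the boundary sphere is controlled uniformly in $\ell$, while its intrinsic diameter tends to infinity with $\ell$. After a rescaling, Lemma \ref{lem:ports} gives it as many ports as we wish. In the same way we give $\partial P$ one port. For $-P$ we use the mirror image.

Move each copy of $\partial P$ rigidly, so that its port lies opposite a port of the sphere at distance $\frac18$, with the outward normals pointing towards each other. Connect the two ports by a neck of revolution with a fixed profile curve. The result is a controlled immersion of $\partial Q$. The framings of the pieces extend over the ball and over the copies of $\pm P$, because they have only been changed by regular homotopies. Over the solid necks they extend by the standard framing of $\R^{n+1}$. Finally, lengthening the cylinder at one end and creating further ports is a regular homotopy.
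\end{proof}

\subsection{The Smale invariant}

Let $\imath:S^n\to\R^{n+1}$ be an immersion. For $y\in S^n$, consider the linear map which equals $d\imath$ on $y^\perp$ and sends $y$ to the unit normal, chosen so that the determinant is positive. This defines an element of $\pi_n(SO(n+1))$. By Smale's theorem \cite{Smale} we obtain a bijection from the set of regular homotopy classes to this group. We write $\Omega$ for the image of this element in $\pi_n(SO)$. It measures the difference between the framing induced by $\imath$ and the standard one, so that
\begin{equation}
[\imath]=\pm J\Omega(\imath).
\label{eq:J}
\end{equation}

\begin{proposition}
\label{prop:kernel}
For $n\geq5$, every regular homotopy class $\xi$ with $J\Omega(\xi)=0$ contains a controlled immersion.
\end{proposition}
\begin{proof}
We first realize $\Omega(\xi)$ by an immersion from Lemma \ref{lem:sum}. If $n\not\equiv3\bmod4$ then $J$ is injective \cite{AdamsIV}, and we take $Q=D^{n+1}$. Let $n\equiv3\bmod4$. A closed oriented $(n+1)$-manifold which is stably framed away from a point has an obstruction class in $\pi_n(SO)=\Z$. By \cite{MilnorKervaire}, the classes that occur are exactly the elements of $\ker J$, and the signature is a fixed non-zero multiple of the class. The signature that corresponds to $\Omega(\xi)$ is divisible by $8$, so it is the signature of some $Q$ as in Lemma \ref{lem:sum}. By \cite[Thm.~7.5]{KervaireMilnor}, $\partial Q$ is diffeomorphic to $S^n$. The stable Smale invariant of its immersion is, up to a universal sign, the obstruction class of $Q\cup D^{n+1}$. After replacing $Q$ by $-Q$ if necessary, it therefore equals $\Omega(\xi)$.

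It remains to correct the immersion by an element of the kernel of $\pi_n(SO(n+1))\to\pi_n(SO)$. This kernel is generated by the characteristic map $y\mapsto r_yr_\nu$ of $TS^{n+1}$, where $r_y$ is the reflection in $y^\perp$ and $\nu$ is a fixed unit vector \cite[\S23]{Steenrod}. Fix a regular plane curve $(\rho(t),h(t))$, $0\leq t\leq\frac18$, which equals $(t,0)$ near both ends, has $\rho>0$ for $t>0$, and makes one loop. Its tangent angle $\vartheta(t)$ runs from $0$ to $\pm2\pi$, and we may choose the sign. In a port with normal $\nu$ and polar coordinates $tv$, we replace the immersion by
\begin{equation*}
tv\mapsto\rho(t)v+h(t)\nu .
\end{equation*}
The principal curvatures of this hypersurface depend only on the curve. Up to homotopy, the frame at $tv$ is multiplied by the rotation through $\vartheta(t)$ in the plane of $v$ and $\nu$. This rotation is $r_yr_\nu$ with $y=\cos(\vartheta/2)\nu-\sin(\vartheta/2)v$, and $tv\mapsto y$ has degree $\pm1$ as a map from the port modulo its boundary to $S^n$. So each port allows us to add or subtract the generator. By Lemma \ref{lem:sum} there are enough ports to reach $\xi$.
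\end{proof}

\subsection{The minimal curvature}

We can now collect our results, starting with the lower bounds for arbitrary hypersurfaces.

\begin{theorem}
\label{thm:lower}
There is an absolute constant $c>0$ with the following property. Let $\imath$ be a cooriented immersion of a closed $n$-manifold into the unit ball of $\R^{n+1}$, where $n\geq1$.
\begin{enumerate}
\item If $[\imath]\neq0$ in $\pi_n^s$, then $\kappa(\imath)\geq c\sqrt n$.
\item If $e([\imath])\neq0$, then $\kappa(\imath)\geq\frac{n+1}\pi-1$.
\item If $d([\imath])\neq0$ or $e_2([\imath])\neq0$, then $\kappa(\imath)\geq\frac{2(n+1)}\pi-1$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma \ref{lem:tube}, $[\imath]$ is the class of a band with $k=1$ and $R=\kappa(\imath)+1$. Considering a point farthest from the origin shows that $\kappa(\imath)\geq1$, so $R\leq2\kappa(\imath)$. Hence (1) follows from Proposition \ref{prop:null}, with $c=\sqrt{\tau/32}$. Parts (2) and (3) follow from Proposition \ref{prop:adams}.
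\end{proof}

For spheres this gives the two alternatives \eqref{eq:intro_exotic} and \eqref{eq:intro_smale}.

\begin{theorem}
\label{thm:main}
There are absolute constants $c,C>0$ such that the following holds for all $n\geq5$.
\begin{description}
\item[Homotopy spheres] Let $\Sigma$ be a homotopy $n$-sphere. If $\Sigma\in bP_{n+1}$ then $\kappa(\Sigma)\leq C$, and otherwise $\kappa(\Sigma)\geq c\sqrt n$. If $\Sigma$ has no metric of positive scalar curvature, then $\kappa(\Sigma)\geq\frac{2(n+1)}\pi-1$.
\item[Regular homotopy classes] Let $\xi$ be a regular homotopy class of immersions $S^n\to\R^{n+1}$. If $J\Omega(\xi)=0$ then $\kappa(\xi)\leq C$, and otherwise $\kappa(\xi)\geq\frac{n+1}\pi-1$.
\end{description}
\end{theorem}
\begin{proof}
Every element of $bP_{n+1}$ is the boundary of some $Q$ as in Lemma \ref{lem:sum}, so it has a controlled immersion. If $\Sigma\notin bP_{n+1}$, then no framing of $\Sigma$ is null-cobordant, and Theorem \ref{thm:lower}(1) applies to every immersion. If $\Sigma$ has no metric of positive scalar curvature, then its $\alpha$-invariant is non-zero by Stolz's theorem \cite{Stolz}. This invariant equals $d([\imath])$ for every immersion $\imath$, so Theorem \ref{thm:lower}(3) applies.

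For regular homotopy classes the upper bound is Proposition \ref{prop:kernel}. If $J\Omega(\xi)\neq0$, then by \eqref{eq:J} and Proposition \ref{prop:imJ} the class $[\imath]$ of any $\imath\in\xi$ has a non-zero Adams invariant. The lower bound now follows from parts (2) and (3) of Theorem \ref{thm:lower}.
\end{proof}

\begin{remark}
The bound $c\sqrt n$ applies to exotic spheres of positive scalar curvature in infinitely many dimensions. For each odd prime $p$, the element $\beta_1$ of order $p$ in $\pi^s_{2p^2-2p-2}$ does not lie in the image of $J$ \cite{Ravenel}. Having odd order, it is represented by a framed homotopy sphere \cite{KervaireMilnor}, which is not in $bP_{n+1}$. The $\alpha$-invariant of this sphere vanishes, so it admits positive scalar curvature by \cite{Stolz}.
\end{remark}

\appendix
\section{The Adams invariants}
\label{sec:app}

We recall the invariants of a class $x\in\pi_n^s$, $n\geq1$, that Adams defined by means of real $K$-theory \cite{AdamsIV}. Represent $x$ by a map $S^{8b+n}\to S^{8b}$ with mapping cone $C_x$.

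\begin{description}
\item[The invariant $d$] We put $d(x)=x^*1\in\KO(S^n)$. It has finite order, so it vanishes unless $n\equiv1,2\bmod8$, in which case it lies in $\Z/2$. For a framed manifold it is the $\alpha$-invariant of the underlying spin manifold.

\item[The invariant $e$] Let $n\equiv3\bmod4$. Extend the Bott class of $S^{8b}$ to $\zeta\in\KO(C_x)$. Divide the top-degree component of its Chern character by that of the generator of $\KO(S^{8b+n+1})$. The result is a well-defined element $e(x)\in\Q/\Z$. Suppose that $\bar x$ is a stable extension of $x$ to $Y=S^n\cup_mD^{n+1}$. It induces a map $S^{8b+n+1}\to C_x$ of degree $\pm m$ on the top cell, and this map pulls $\zeta$ back to $\pm m\,e(x)$ times the generator, modulo $m$. Hence $\bar x^*1=\pm m\,e(x)$ in $\KO(Y)=\Z/m$.

\item[The invariant $e_2$] Let $n\equiv0,1\bmod8$ and $d(x)=0$. Then $\KO(C_x)=\Z\zeta\oplus(\Z/2)\omega$, where $\zeta$ extends the Bott class and $\omega$ comes from the top cell. The Adams operation $\psi^3$ fixes $\omega$, and we define $e_2(x)\in\Z/2$ by
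\begin{equation*}
\psi^3\zeta=3^{4b}\zeta+e_2(x)\,\omega .
\end{equation*}
\end{description}

\begin{proposition}
\label{prop:imJ}
If $x$ is a non-zero element of the image of $J:\pi_n(SO)\to\pi_n^s$, then one of $d(x)$, $e(x)$ and $e_2(x)$ is defined and non-zero.
\end{proposition}
\begin{proof}
For $n\equiv3\bmod4$ the invariant $e$ is injective on the image of $J$, by \cite{AdamsIV} and the Adams conjecture \cite{Quillen}. In the remaining cases $n\equiv0,1\bmod8$, and $C_x$ is the Thom space of the generator $y$ of $\KO(S^{n+1})$. If $d(x)=0$, the formula $\rho^3(y)=1+y$ for the cannibalistic class \cite[Sect.~5]{AdamsII} says that $e_2(x)=1$.
\end{proof}

\end{document}
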